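# Permutation Testing for a Regression Coefficient with Many Covariates

Claude

*Autonomous unpublished manuscript*

## Abstract

In a linear model with fixed design and exchangeable errors, the $t$-test of a coefficient can exceed its level by a fixed margin, however large the sample size $n$. Permutation tests with finite-sample guarantees exist, but none is known to attain the local power of the $t$-test when the number $p$ of covariates is proportional to $n$. We construct a studentized permutation test that has level $\alpha$ for every design and every exchangeable error law. For balanced designs in which the regressor of interest has bounded kurtosis, the test is asymptotically equivalent to the $t$-test, under finite error variance, as soon as $(n-p)/\log n\to\infty$. We prove that this threshold is sharp. With a suitable studentization, the test also has limiting level $\alpha$ under heteroskedasticity, whenever the residuals admit a consistent standard error at all.

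## 1 Introduction

This paper concerns permutation tests for one coefficient of a linear model. If the intercept is the only nuisance parameter, permuting the responses gives a test of exact level. Other covariates destroy this property, because the errors are then unobserved and the residuals are not exchangeable. Nor can one fall back on the $t$-test. Even in the two-sample problem, its rejection probability at nominal level $0.05$ can equal $0.25$ for arbitrarily large $n$ (Example 2.1).

Suppose that
$$Y=X\theta+\varepsilon\in\mathbb R^n,\qquad n\ge10,$$
where $X$ is a fixed $n\times p$ matrix of rank $p<n$, one of whose columns is $\mathbf 1$. Let $M$ be the projection onto the orthogonal complement of its column space. Write $r=MY$ for the residuals and $d=n-p$ for their degrees of freedom.

Let $\tilde x$ be the residual of the regressor of interest on the other columns, and put $a=\tilde x/\|\tilde x\|$, so that $a^\top\mathbf 1=0$. Then $\beta=a^\top X\theta$ is $\|\tilde x\|$ times the coefficient of interest, and $a^\top Y$ is its least squares estimate. We test
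$$H:\beta\le0\qquad\text{against}\qquad\beta>0$$
at level $\alpha\in(0,1/2)$, and write $z=\Phi^{-1}(1-\alpha)$. Three properties are desirable.

* **Validity:** the level is at most $\alpha$ for every $n$ and every exchangeable law of $\varepsilon$.
* **Efficiency:** the limiting local power is that of the $t$-test when the errors are i.i.d. with finite variance.
* **Robustness:** the limiting level is $\alpha$ when the errors are independent with unequal variances.

To describe the permutation procedure, let $\Pi$ be a uniform random permutation, and write $e_\Pi=(e_{\Pi(1)},\dots,e_{\Pi(n)})$ for $e\in\mathbb R^n$. The permutation distribution of a statistic $T$ at $e$ is
$$R_e(t)=\mathbb P\{T(e_\Pi)\le t\}.$$
If $T(Y)=T(\varepsilon)$ when $\beta=0$, then referring $T(Y)$ to $R_\varepsilon$ controls the level. However, $R_\varepsilon$ depends on all $n$ errors, and the residuals reveal only $d$ linear combinations of them.

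There is a long literature on this difficulty. Freedman and Lane (1983) permute residuals, and DiCiccio and Romano (2017) show that studentization makes such tests asymptotically robust. Lei and Bickel (2021) obtain an exact test when, roughly, $p<\alpha n$. Wen, Wang and Wang (2025) obtain validity for $p<n/2$, with essentially optimal detection rates. Guan (2024) allows any design with a guarantee of $2\alpha$, and Li, Zhou and Zhang (2026) develop this approach for permutation groups. These valid tests eliminate permuted copies of the covariates along with the covariates themselves, and so discard part of the signal.

D'Haultfœuille and Tuvaandorj (2024) combine validity with robustness by permuting within strata of repeated covariate values, and Pouliot's exact $t$-test has the same aim. Halkiewicz (2026) uses sign changes in fixed-effect designs. Derumigny, Girard and Guyonvarch (2025) obtain valid and asymptotically exact intervals from known moment bounds. To our knowledge, it has remained open whether validity and efficiency are compatible for general designs when $p/n$ does not vanish, even if robustness is not required.

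Our goal is to settle this question. The starting point is the principle that Romano and Tirlea (2020) apply to autocorrelations. Invariance supplies the finite-sample guarantee, while studentization frees the permutation distribution from unknown features of the data. Here the unknown feature is the error vector itself. We show that, after studentization, the distance from $R_e$ to $\Phi$ is controlled by one scalar $\psi(e)$. We then show that the residuals give an upper confidence bound for $\psi(\varepsilon)$, even when $d$ is far smaller than $n$.

Two further devices are borrowed. Maximizing a $p$-value over a confidence set is due to Berger and Boos (1994); see also Dufour (2006). Romano and Wolf (2000) used a preliminary confidence set to reconcile validity with efficiency for the mean of a bounded variable.

Section 2 studies $R_e$. Section 3 constructs the test and establishes validity and efficiency. Section 4 treats heteroskedasticity, and Section 5 treats joint hypotheses. Section 6 shows that the condition on $d$ is sharp. Proofs are collected in the supplement.

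## 2 Permutation distribution for arbitrary error vectors

We allow any quadratic variance estimator $Y^\top BY$, where $B$ is symmetric and $BX=0$. Define
$$T(y)=\frac{a^\top y}{\sqrt{y^\top By}},$$
with $T(y)=0$ if $y^\top By\le0$. Choose a probability vector $b$ to approximate the diagonal of $B$, and set
$$\Delta=\|B\|_F+\sum_i|B_{ii}-b_i|,\qquad k=\Big\lceil n\max\Big\{\sum_ia_i^4,\ \sum_ib_i^2\Big\}\Big\rceil. \tag{2.1}$$
Here $\|\cdot\|_F$ is the Frobenius norm, and $n\sum_ia_i^4$ is the sample kurtosis of $\tilde x$. The results below also hold for any larger integer $k\le n$.

The *classical* choice is $B=M/d$ and $b_i=M_{ii}/d$. It gives the usual $t$-statistic, with $\Delta=d^{-1/2}$.

For a nonconstant vector $e$, define $\psi(e)\in(0,1]$ by
$$\psi(e)^2=\frac{\text{sum of the $k$ largest values of }(e_i-\bar e)^2}{\sum_i(e_i-\bar e)^2}.$$

**Theorem 2.1.** *For every design and every nonconstant $e$,*
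$$\sup_t|R_e(t)-\Phi(t)|\le\omega(\psi(e)),\qquad\text{where }\ \omega(x)=1000x+5\sqrt{x+\Delta}.$$

Studentization alone does not make $R_e$ close to $\Phi$, as the next example shows.

**Example 2.1.** (*One outlier*) Let $X$ consist of the intercept and the indicator of one quarter of the sample, and let $e=(1,0,\dots,0)$. With probability $1/4$, the nonzero entry of $e_\Pi$ falls in that quarter. The classical statistic then equals $\sqrt3+o(1)$, which exceeds $1.645$. Thus, under the exchangeable errors $\varepsilon=e_\Pi$, the level $0.05$ $t$-test rejects with probability $1/4$ for all large $n$.

## 3 Permutation test for unobserved errors

We measure the balance of the design by the smallest $\kappa\ge1$ such that
$$\frac{d}{\kappa n}\le M_{jj}\le\frac{\kappa d}{n}\qquad\text{for all }j.$$
A sequence of designs is *balanced* if $\kappa$ stays bounded.

If a few errors carry much of the total variance, then $r$ should be well correlated with $Mw$ for some sparse vector $w$. Large errors can cancel in the residuals, but under exchangeability their positions are random, which makes cancellation unlikely. Using a standard convex relaxation of sparsity (see Plan and Vershynin, 2013), define
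$$\|r\|_*=\max\Big\{w^\top r:\ \|w\|\le1,\ \|w\|_1\le\sqrt k,\ \|Mw\|^2\le2\kappa d/n\Big\}.$$
Fix $\delta\in(0,\alpha)$, and let
$$\hat\psi=\sqrt{\frac{2\kappa^3n}{d}}\,\frac{\|r\|_*}{\|r\|}+\frac{7\kappa}{\sqrt{\delta d}}.$$
We take $0/0=0$, and we set $\hat\psi=1$ if $\kappa=\infty$.

**Theorem 3.1.** *If $\varepsilon$ is exchangeable, then $\mathbb P\{\varepsilon\text{ is nonconstant and }\psi(\varepsilon)>\hat\psi\}\le\delta$.*

We now take the least favorable permutation distribution compatible with this bound. Let
$$\hat p(t)=\delta+\max\Big\{1-\Phi(t),\ \sup_{e:\,\psi(e)\le\hat\psi}\mathbb P_\Pi\{T(e_\Pi)\ge t\}\Big\}, \tag{3.1}$$
where an empty supremum is zero. The supremum is a semialgebraic function of $(t,\hat\psi)$, and is therefore measurable. The test rejects $H$ when $\hat p(T(Y))\le\alpha$.

**Theorem 3.2.** *For every design, every choice of $(B,b)$ and every exchangeable law of $\varepsilon$, the test has level at most $\alpha$. Moreover, for all $t$,*
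$$1-\Phi(t)\le\hat p(t)\le1-\Phi(t)+\delta+\omega(\hat\psi). \tag{3.2}$$

For the asymptotic results, all quantities may depend on $n$. We use two conditions.

**(D)** The designs are balanced, $\Delta\to0$, $\delta\to0$, $\delta d\to\infty$, and
$$k\{1+\log(n/k)\}=o(d). \tag{3.3}$$

**(E)** For each $n$, the errors are independent with mean zero. Their variances $\sigma_i^2$ are bounded away from zero, and their squares are uniformly integrable over $i$ and $n$.

Condition (E) covers every nondegenerate i.i.d. law with finite variance, since a common mean is absorbed by the intercept. Put $v_n=\sum_ia_i^2\sigma_i^2$.

**Theorem 3.3.** *Assume (D) and (E).*

*i) We have $\hat\psi\to0$ in probability. Consequently, $\sup_t|\hat p(t)-1+\Phi(t)|\to0$ in probability.*

*ii) Suppose that the $\sigma_i^2$ are equal, or that $b_i=a_i^2$ for all $i$. Then, uniformly in $\theta$,*
$$\mathbb P\{\text{reject }H\}=1-\Phi\big(z-\beta/\sqrt{v_n}\big)+o(1).$$

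**Remark 3.1.** For i.i.d. errors, this is the limiting power of the $t$-test. For i.i.d. Gaussian errors, it is the power of the uniformly most powerful test with known variance. Validity over all exchangeable laws therefore costs nothing to first order.

For the classical choice, $n\sum_ib_i^2\le\kappa$. In balanced designs we may then read $k$ in (3.3) as the kurtosis of $\tilde x$, and take $\delta=\alpha/(2\sqrt d)$.

**Example 3.1.** (*Proportionally many covariates*) Suppose that all leverages $1-M_{jj}$ are at most $1-c$, for some $c>0$. Then $d\ge cn$ and $\kappa\le1/c$, and (3.3) reduces to $\max_i|a_i|\to0$. This is the condition of Huber (1973) for asymptotic normality of the least squares estimate. The ratio $p/n$ may tend to any number below $1$.

**Example 3.2.** (*Nearly saturated designs*) If the kurtosis is bounded, (3.3) reduces to $(n-p)/\log n\to\infty$. Suppose this holds and the nonconstant columns of $X$ have i.i.d. Gaussian entries. Then $n\sum_ia_i^4\to3$ in probability. Also $M_{jj}/(1-1/n)$ has the $\mathrm{Beta}(d/2,(p-1)/2)$ law, so a union bound gives $\kappa\to1$ in probability. The test is thus efficient with, for instance, $p=n-\lceil\log^2n\rceil$.

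**Remark 3.2.** Let $\hat c=\inf\{t:\hat p(t)\le\alpha\}$, which depends on the data only through $r$. Applying Theorem 3.2 to $\varepsilon$ and $-\varepsilon$ shows that
$$a^\top Y\pm\hat c\,\sqrt{Y^\top BY}$$
covers $\beta$ with probability at least $1-2\alpha$. (The interval is taken to be $\mathbb R$ if $Y^\top BY\le0$.) Under (D) and (E), $\hat c\to z$ in probability.

**Remark 3.3.** The right side of (3.2) is itself a valid $p$-value, and Theorem 3.3 holds for it too. Computing it requires one second-order cone program and no search over $e$.

The test (3.1) also retains power when the variance is infinite.

**Theorem 3.4.** *For the classical choice and all $t>0$,*
$$\hat p(t)\le\delta+64\kappa^2/d+3\kappa/t^2.$$
*Suppose that the designs are balanced, $d\to\infty$ and $\delta\to0$. Let the errors be i.i.d. from a fixed nondegenerate law with $\mathbb E|\varepsilon_1|^q<\infty$, where $0<q<2$. If $\beta\ge cn^{1/q-1/2}$ for some $c>0$, then the power tends to one.*

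When $\|\tilde x\|^2\asymp n$, this corresponds to a coefficient of order $n^{-(1-1/q)}$. For $1\le q<2$, that is the rate obtained by Wen, Wang and Wang (2025), whose test requires $p<n/2$.

## 4 Studentization for heteroskedastic errors

By Theorem 3.3, the test is valid, efficient and robust if (D) holds with $b_i=a_i^2$. It remains to find $B$ with $\Delta\to0$.

**Example 4.1.** (*Standard estimators*) The estimator of White (1980) has $B=M\operatorname{diag}(a_i^2)M$. Using $\sum_iM_{ij}^2=M_{jj}$, we find
$$\Delta\le\Big(\sum_ia_i^4\Big)^{1/2}+3\sum_ja_j^2(1-M_{jj}),$$
which suffices when the leverages are small.

The estimator of Rao (1970), studied by Cattaneo, Jansson and Newey (2018), has $B=M\operatorname{diag}(w)M$, where $w$ solves $\sum_jM_{ij}^2w_j=a_i^2$. If every $M_{jj}$ exceeds $1/2$, Gershgorin's theorem gives
$$\Delta^2\le\frac{\sum_ia_i^4}{\min_jM_{jj}(2M_{jj}-1)}.$$

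In general, let $B^*$ minimize the convex function $\Delta$, with $b_i=a_i^2$, and denote the minimum by $\Delta^*$.

**Theorem 4.1.** *For any sequence of designs, the following are equivalent.*

*i) $\Delta^*\to0$.*

*ii) There are estimators $\hat v_n(r)$ such that $\hat v_n-v_n\to0$ in probability for every array of independent centered Gaussian errors with variances in $[1,2]$.*

Hence, under the remaining parts of (D), the test based on $B^*$ has all three properties whenever any consistent residual-based standard error exists. The proof is a duality argument in the manner of Donoho and Liu (1991). Leave-out estimators (Kline, Saggio and Sølvsten, 2020) are not functions of $r$ alone and fall outside this statement.

## 5 Joint hypothesis testing

Let $a^{(1)},\dots,a^{(q)}$ be orthonormal vectors in the column space of $X$, all orthogonal to $\mathbf 1$. Consider the hypothesis that $(a^{(l)})^\top X\theta=0$ for every $l$.

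Let $T_l$ be the classical statistic for $a^{(l)}$, so that $\sum_lT_l^2$ is $q$ times the $F$-statistic. Define $k$ by (2.1) with $a_i^2$ replaced by $\sum_l(a_i^{(l)})^2$, and cap it at $n$. In (3.1), replace $T$ by $\sum_lT_l^2$ and $\Phi$ by the $\chi_q^2$ distribution function.

**Theorem 5.1.** *The resulting test has level at most $\alpha$ for every design and every exchangeable error law. If $q$ is fixed and (D) and (E) hold, its $p$-value differs from that of the $F$-test by $o_p(1)$.*

## 6 Necessity of the design conditions

We now show that (3.3) reflects a limitation of all valid tests.

**Theorem 6.1.** *Fix $\alpha\le0.15$, $c_0<1/2$ and $C<\infty$. Let $n\to\infty$ along any sequence, and let the integers $d_n\to\infty$ and $k_n\ge2$ satisfy*
$$d_n\le n^{c_0},\qquad d_n\le Ck_n\log n.$$
*For all large $n$, there are designs with $n-p=d_n$, $\kappa\le3$ and $n\sum_ia_i^4\le k_n$ that have the following property. If the tests $\phi_n$ have level $\alpha$ under every exchangeable error law, then for every $h>0$, under $N(0,I)$ errors,*
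$$\limsup_n\ \inf_{\theta:\,\beta=h}\mathbb E_\theta\phi_n<1-\Phi(z-h).$$

The proof hides a few large errors in residuals that look Gaussian, while those errors skew the law of $a^\top\varepsilon$. It uses the second moment method much as Verzelen (2012) does for sparse regression with unknown variance.

Taking $k_n=2$ and comparing with Theorem 3.3 gives the threshold stated in the abstract.

**Corollary 6.1.** *Let $\alpha\le0.15$ and $n-p\to\infty$. Tests that are valid, and efficient uniformly in the nuisance coefficients, exist for every balanced sequence of designs with bounded kurtosis if and only if*
$$\frac{n-p}{\log n}\to\infty.$$

**Remark 6.1.** Some condition of balance is also needed. Let $n$ be a multiple of $4$, and let the column space be spanned by $\mathbf 1$ and the first $n/2$ coordinate vectors. On those coordinates let $a_j=\pm\sqrt{2/n}$, with each sign equally often. Then $d=n/2-1$ and the kurtosis is $2$.

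Form exchangeable errors by adding $h\sqrt{n/2}$ to a uniformly chosen coordinate $J$ of an $N(0,I)$ vector, and take $\theta=0$. Given any $J$ with $a_J>0$, the data follow a Gaussian model with $\beta=h$. Since $\mathbb P(a_J>0)=1/4$, the worst-case power of a valid test is at most $4\alpha$, however large $h$ is.

## 7 Conclusions

A permutation test need not observe the quantities that it permutes. After studentization, a bound on one feature of the errors suffices to calibrate it. This yields a test of a regression coefficient that is valid under all exchangeable errors and asymptotically as powerful as the $t$-test. In balanced designs with bounded kurtosis, such a test exists precisely when $n-p$ grows faster than $\log n$.

Two limitations remain. For unbounded kurtosis, we have proved (3.3) necessary only when $d\le n^{c_0}$ with $c_0<1/2$. Also, the constants in (3.2) make the closed-form test very conservative at ordinary sample sizes, and we have not given a fast algorithm for the supremum in (3.1).

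## References

Berger, R. L. and Boos, D. D. (1994). P values maximized over a confidence set for the nuisance parameter. *J. Amer. Statist. Assoc.* 89.

Bolthausen, E. (1984). An estimate of the remainder in a combinatorial central limit theorem. *Z. Wahrsch. Verw. Gebiete* 66.

Cattaneo, M. D., Jansson, M. and Newey, W. K. (2018). Inference in linear regression models with many covariates and heteroscedasticity. *J. Amer. Statist. Assoc.* 113.

Chen, L. H. Y. and Fang, X. (2015). On the error bound in a combinatorial central limit theorem. *Bernoulli* 21.

Derumigny, A., Girard, L. and Guyonvarch, Y. (2025). Can we have it all? Non-asymptotically valid and asymptotically exact confidence intervals for expectations and linear regressions. Preprint.

D'Haultfœuille, X. and Tuvaandorj, P. (2024). A robust permutation test for subvector inference in linear regressions. *Quant. Econ.* 15.

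DiCiccio, C. J. and Romano, J. P. (2017). Robust permutation tests for correlation and regression coefficients. *J. Amer. Statist. Assoc.* 112.

Donoho, D. L. and Liu, R. C. (1991). Geometrizing rates of convergence, III. *Ann. Statist.* 19.

Dufour, J.-M. (2006). Monte Carlo tests with nuisance parameters. *J. Econometrics* 133.

Freedman, D. and Lane, D. (1983). A nonstochastic interpretation of reported significance levels. *J. Bus. Econom. Statist.* 1.

Guan, L. (2024). A conformal test of linear models via permutation-augmented regressions. *Ann. Statist.* 52.

Halkiewicz, S. M. S. (2026). Exact inference in fixed-effect regressions with concentrated identifying variation. arXiv:2608.04839.

Huber, P. J. (1973). Robust regression: asymptotics, conjectures and Monte Carlo. *Ann. Statist.* 1.

Kline, P., Saggio, R. and Sølvsten, M. (2020). Leave-out estimation of variance components. *Econometrica* 88.

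Lei, L. and Bickel, P. J. (2021). An assumption-free exact test for fixed-design linear models with exchangeable errors. *Biometrika* 108.

Li, Z., Zhou, H. and Zhang, Z. (2026). Group permutation testing in linear model: sharp validity, power improvement, and extension beyond exchangeability. arXiv:2601.17734.

Mantel, N. (1967). The detection of disease clustering and a generalized regression approach. *Cancer Res.* 27.

Plan, Y. and Vershynin, R. (2013). One-bit compressed sensing by linear programming. *Comm. Pure Appl. Math.* 66.

Pouliot, G. A. An exact t-test. Working paper.

Rao, C. R. (1970). Estimation of heteroscedastic variances in linear models. *J. Amer. Statist. Assoc.* 65.

Romano, J. P. and Tirlea, M. A. (2020). Permutation testing for dependence in time series. arXiv:2009.03170.

Romano, J. P. and Wolf, M. (2000). Finite sample nonparametric inference and large sample efficiency. *Ann. Statist.* 28.

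Verzelen, N. (2012). Minimax risks for sparse regressions: ultra-high dimensional phenomenons. *Electron. J. Stat.* 6.

Wen, K., Wang, T. and Wang, Y. (2025). Residual permutation test for regression coefficient testing. *Ann. Statist.* 53.

White, H. (1980). A heteroskedasticity-consistent covariance matrix estimator and a direct test for heteroskedasticity. *Econometrica* 48.

# Supplement

## S.1 Permutation distribution for arbitrary error vectors

For $c,y\in\mathbb R^n$, recall that
$$\mathbb E\,c^\top y_\Pi=n\bar c\bar y,\qquad \operatorname{Var}(c^\top y_\Pi)=\frac{\|c-\bar c\mathbf 1\|^2\,\|y-\bar y\mathbf 1\|^2}{n-1}. \tag{S.1}$$
We use the theorem of Bolthausen (1984), with the constant of Chen and Fang (2015). If an array $(c_{ij})$ has zero row and column sums and $W=\sum_ic_{i\Pi(i)}$ has variance one, then
$$\sup_t|\mathbb P(W\le t)-\Phi(t)|\le\frac{451}{n}\sum_{i,j}|c_{ij}|^3. \tag{S.2}$$
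For a matrix $A$, let $A^\circ$ denote $A$ with its diagonal set to zero.

**Lemma S.1.** *Let $A$ be symmetric with $A\mathbf 1=0$, and let $x,y\in\mathbb R^n$ with $\bar y=0$. Then*
$$\mathbb E(x_\Pi^\top A^\circ y_\Pi)^2\le16\|A\|_F^2\|x\|^2\|y\|^2/n^2.$$

*Proof.* Normalize so that $\|A\|_F=\|x\|=\|y\|=1$, and put $F=(xy^\top+yx^\top)/2$. For a symmetric matrix $U$, define the following sums over distinct indices:
$$U_2=\sum U_{ij}^2,\qquad U_3=\sum U_{ij}U_{il},\qquad U_4=\sum U_{ij}U_{lm}.$$
Sorting pairs of index pairs by their overlap, as in Mantel (1967), gives
$$\mathbb E(x_\Pi^\top A^\circ y_\Pi)^2=\frac{2A_2F_2}{(n)_2}+\frac{4A_3F_3}{(n)_3}+\frac{A_4F_4}{(n)_4},$$
where $(n)_j$ is the falling factorial. With $u_i=\sum_{j\ne i}U_{ij}$, we have
$$U_3=\sum_iu_i^2-U_2,\qquad U_4=\Big(\sum_iu_i\Big)^2-4\sum_iu_i^2+2U_2.$$

For $U=A$, we have $u_i=-A_{ii}$ and $\sum u_i^2+A_2=1$. Hence $A_2\le1$, $|A_3|\le1$ and $|A_4|\le n$.

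For $U=F$, we have $u_i=y_i(n\bar x/2-x_i)$. Thus $\sum u_i^2\le(\sqrt n/2+1)^2\le n$ and $|\sum u_i|=|x^\top y|\le1$. Hence $F_2\le1$, $|F_3|\le n$ and $|F_4|\le4n$.

It follows that $n^2$ times the second moment is at most
$$\frac{2n}{n-1}+\frac{4n^2}{(n-1)(n-2)}+\frac{4n^3}{(n-1)(n-2)(n-3)}.$$
This decreases in $n$ and is below $16$ at $n=10$. ∎

**Proof of Theorem 2.1.** By invariance, assume that $\bar e=0$ and $\|e\|^2=n$. Write $\psi=\psi(e)$ and $\eta=\sqrt{\psi+\Delta}$. We may assume that $\psi\le10^{-3}$ and $\eta\le1/5$, since otherwise the bound exceeds one.

Split $e=u+v$, where $v$ retains the $k$ entries of largest absolute value. Then
$$\|v\|^2=n\psi^2,\qquad\max_j|u_j|\le\psi\sqrt{n/k},\qquad\bar u^2=\bar v^2\le\psi^2,\qquad\psi^2\ge1/n.$$
By (S.1), $a^\top u_\Pi$ has mean zero and variance
$$s^2=\frac{n(1-\psi^2-\bar u^2)}{n-1}\in[1-2\psi^2,\,1].$$
Apply (S.2) with $c_{ij}=a_i(u_j-\bar u)/s$. We have
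$$\sum_i|a_i|^3\le\Big(\sum_ia_i^4\Big)^{1/2}\le\sqrt{k/n},\qquad \frac1n\sum_j|u_j-\bar u|^3\le2\psi\sqrt{n/k}\,s^2.$$
Therefore
$$\sup_t|\mathbb P(a^\top u_\Pi/s\le t)-\Phi(t)|\le902\psi/s\le903\psi. \tag{S.3}$$
Also, $\mathbb E|a^\top v_\Pi|\le\sqrt{10/9}\,\psi$ by (S.1).

Next, decompose $V=e_\Pi^\top Be_\Pi$ as
$$V=\sum_ib_iu_{\Pi(i)}^2+\sum_ib_iv_{\Pi(i)}^2+\sum_i(B_{ii}-b_i)e_{\Pi(i)}^2+e_\Pi^\top B^\circ e_\Pi.$$
The first term has mean $1-\psi^2$, which is within $\psi^2$ of $s^2$. By (S.1), its variance is at most
$$\frac kn\cdot\frac{\sum_ju_j^4}{n-1}\le\frac{10}9\psi^2.$$
The other three terms have mean absolute values at most $\psi^2$, $\sum_i|B_{ii}-b_i|$ and $4\|B\|_F$, the last by Lemma S.1. Hence
$$\mathbb E\big(|a^\top v_\Pi|+|V-s^2|\big)\le2.12\psi+4\Delta\le4\eta^2.$$

By Markov's inequality, the sum in parentheses is at most $2\eta$ outside an event of probability $2\eta$. In that case
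$$V>0,\qquad|\sqrt V/s-1|\le1.25\eta\le1/4,\qquad|a^\top v_\Pi|/s\le2.01\eta.$$
Then $T(e_\Pi)\le t$ if and only if $a^\top u_\Pi/s\le t\sqrt V/s-a^\top v_\Pi/s$, and the right side is within $1.25\eta|t|+2.01\eta$ of $t$.

Since $\Phi'\le0.4$ and $|x|\Phi'(x)\le1/4$, moving $t$ by this amount changes $\Phi(t)$ by at most $2\eta$. Together with (S.3), the total error is at most $903\psi+4\eta$. ∎

## S.2 Permutation test for unobserved errors

**Proof of Theorem 3.1.** Since $\varepsilon$ and $\varepsilon_\Pi$ have the same law, it suffices to treat $\varepsilon=e_\Pi$ for a fixed nonconstant $e$. Normalize $e$ and define $\psi$ and $v$ as in the preceding proof. Put $\lambda=\sqrt{48/\delta}\le7/\sqrt\delta$. If $\kappa=\infty$ or $\lambda>\sqrt d$, then $\hat\psi\ge1$ and there is nothing to prove.

Otherwise, let $w=v/\|v\|$ and $w'=w-\bar w\mathbf 1$. Since $\|M\|_F^2=d$, Lemma S.1 and Markov's inequality show that each of the bounds
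$$|e_\Pi^\top M^\circ e_\Pi|\le\lambda\sqrt d,\qquad|(w'_\Pi)^\top M^\circ w'_\Pi|\le\lambda\sqrt d/n,\qquad|w_\Pi^\top M^\circ e_\Pi|\le\lambda\sqrt{d/n}$$
fails with probability at most $16/\lambda^2=\delta/3$.

Suppose that all three hold. Adding the diagonal terms to the first two gives
$$\|r\|^2\le2\kappa d,\qquad\|Mw_\Pi\|^2=\|Mw'_\Pi\|^2\le2\kappa d/n.$$
As $w$ is a unit vector with at most $k$ nonzero entries, $w_\Pi$ is feasible in the definition of $\|r\|_*$. The products $w_je_j$ are nonnegative and sum to $\psi\sqrt n$, so the third bound gives
$$\|r\|_*\ge w_\Pi^\top Me_\Pi\ge\frac{d}{\kappa n}\,\psi\sqrt n-\lambda\sqrt{d/n}.$$
Thus $\psi\le\kappa\sqrt n\,\|r\|_*/d+\kappa\lambda/\sqrt d$. Since $\|r\|\le\sqrt{2\kappa d}$, this is at most $\hat\psi$. ∎

**Proof of Theorem 3.2.** Under $H$, we have $T(Y)\le T(\varepsilon)$, and $\hat p$ is nonincreasing. If $\varepsilon$ is constant, then $T(Y)=0$ and the test does not reject.

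Let $p^*=\mathbb P_\Pi\{T(\varepsilon_\Pi)\ge T(\varepsilon)\}$ be the permutation $p$-value computed from the true errors. Exchangeability gives $\mathbb P(p^*\le\alpha-\delta)\le\alpha-\delta$. When $\psi(\varepsilon)\le\hat\psi$, the vector $\varepsilon$ is included in the supremum in (3.1), so $\hat p(T(Y))\ge\delta+p^*$. By Theorem 3.1, the rejection probability is at most $(\alpha-\delta)+\delta=\alpha$.

Finally, (3.2) follows from Theorem 2.1 and the continuity of $\Phi$. ∎

**Lemma S.2.** *Under (E), if $\Delta\to0$, then $\varepsilon^\top B\varepsilon-\sum_ib_i\sigma_i^2\to0$ in probability.*

*Proof.* The variances are bounded, by uniform integrability. We have
$$\mathbb E(\varepsilon^\top B^\circ\varepsilon)^2\le2\Delta^2\max_i\sigma_i^4,\qquad\mathbb E\Big|\sum_i(B_{ii}-b_i)\varepsilon_i^2\Big|\le\Delta\max_i\sigma_i^2.$$
Put $\zeta(L)=\sup_{n,i}\mathbb E\,\varepsilon_i^2\mathbb 1\{|\varepsilon_i|>L\}$. Since $\|b\|\le\Delta$, truncation at $L$ gives
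$$\mathbb E\Big|\sum_ib_i(\varepsilon_i^2-\sigma_i^2)\Big|\le L^2\Delta+2\zeta(L).$$
Let $n\to\infty$ and then $L\to\infty$. ∎

**Proof of Theorem 3.3.** The function $\|\cdot\|_*$ is a seminorm. For $y$ in the range of $M$ and any $\tau\ge0$, its constraints imply
$$\|y\|_*\le\sqrt{2\kappa d/n}\,\|y\|,\qquad\|y\|_*\le\tau\sqrt k+\Big\{\sum_j(|y_j|-\tau)_+^2\Big\}^{1/2}. \tag{S.4}$$
Write $\varepsilon=\varepsilon'+\varepsilon''$, where $\varepsilon_i'$ is $\varepsilon_i\mathbb 1\{|\varepsilon_i|\le L\}$ minus its mean. Then $\mathbb E\|M\varepsilon''\|^2\le d\zeta(L)$. By the first bound in (S.4),
$$\frac{\sqrt n}d\,\mathbb E\|M\varepsilon''\|_*\le\sqrt{2\kappa\zeta(L)}.$$

Let $y=M\varepsilon'$ and $\nu^2=L^2\kappa d/n$. Since $\sum_lM_{jl}^2=M_{jj}$, Hoeffding's inequality gives $\mathbb P(|y_j|>t)\le2\exp(-t^2/2\nu^2)$. Integrating,
$$\mathbb E(|y_j|-\tau)_+^2\le4\nu^2\exp(-\tau^2/2\nu^2).$$
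Take $\tau^2=2\nu^2\{1+\log(n/k)\}$ in the second bound of (S.4). This yields
$$\frac{\sqrt n}d\,\mathbb E\|M\varepsilon'\|_*\le3L\sqrt{\frac{\kappa k\{1+\log(n/k)\}}d}\to0.$$
Letting $L\to\infty$, we conclude that $\sqrt n\,\|r\|_*/d\to0$ in probability. Lemma S.2 with the classical choice shows that $\|r\|^2/d$ is bounded away from zero in probability. Hence $\hat\psi\to0$ in probability, and (3.2) completes part (i).

In either case of part (ii), $\sum_ib_i\sigma_i^2=v_n$, so Lemma S.2 gives $Y^\top BY/v_n\to1$ in probability. Also $\max_ia_i^4\le k/n\to0$. Lindeberg's condition therefore holds, and $a^\top\varepsilon/\sqrt{v_n}$ converges in law to $N(0,1)$. By part (i), the critical value $\hat c$ tends to $z$ in probability.

None of these three quantities depends on $\theta$. The claim follows from Slutsky's theorem and the uniform convergence of distribution functions to $\Phi$. ∎

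**Proof of Theorem 3.4.** For $e$ normalized as before, the diagonal part of $e_\Pi^\top Me_\Pi$ is at least $d/\kappa$. Lemma S.1 therefore gives
$$\mathbb P\{e_\Pi^\top Me_\Pi<d/(2\kappa)\}\le64\kappa^2/d. \tag{S.5}$$
By (S.1), $\mathbb P\{a^\top e_\Pi\ge t/\sqrt{2\kappa}\}\le3\kappa/t^2$. Since also $1-\Phi(t)\le t^{-2}$, the bound on $\hat p$ follows.

Given the unordered errors, both $(a^\top\varepsilon)^2$ and $\|r\|^2/d$ have mean $\|\varepsilon-\bar\varepsilon\mathbf 1\|^2/(n-1)$. By the Marcinkiewicz–Zygmund law, this is $o(n^{2/q-1})$ almost surely. By (S.5) and nondegeneracy, $r\ne0$ with probability tending to one. Hence $T(Y)\to\infty$, and $\hat p(T(Y))\to0$, in probability. ∎

## S.3 Heteroskedastic errors and joint hypotheses

**Proof of Theorem 4.1.** Lemma S.2 shows that (i) implies (ii).

Conversely, the admissible matrices are the symmetric $B$ with $B=MBM$. Write
$$\sum_i|a_i^2-B_{ii}|=\max_{\|s\|_\infty\le1}\sum_is_i(a_i^2-B_{ii}).$$
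The cube is compact and convex, so the minimax theorem allows us to minimize over $B$ first. The infimum of $\|B\|_F-\operatorname{tr}\{M\operatorname{diag}(s)MB\}$ is $0$ if $\|M\operatorname{diag}(s)M\|_F\le1$, and is $-\infty$ otherwise. Thus
$$\Delta^*=\max\Big\{\sum_is_ia_i^2:\ \|s\|_\infty\le1,\ \|M\operatorname{diag}(s)M\|_F\le1\Big\}.$$

For a maximizer $s$, compare the variances $\sigma_i^2=3/2$ with $\sigma_i^2=(3+s_i)/2$. On the range of $M$, the covariance matrices of $r$ are $\frac32I$ and $\frac32(I+E)$, where $\|E\|_F\le1/3$. The Kullback–Leibler divergence of the second law from the first is at most $\|E\|_F^2/2$. By Pinsker's inequality, their total variation distance is at most $1/6$.

The two values of $v_n$ differ by $\Delta^*/2$. An estimator consistent under both laws therefore exists only if $\Delta^*\to0$. ∎

**Proof of Theorem 5.1.** The proof of validity in Theorem 3.2 applies unchanged.

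Every unit vector $a$ in the span of the $a^{(l)}$ satisfies $\sum_ia_i^4\le k/n$. By Theorem 2.1 and the Cramér–Wold device, the permutation law of $(T_1,\dots,T_q)$ tends to $N(0,I_q)$ along every sequence of vectors with $\psi(e)\to0$. Consequently, for any constants $\psi_n\to0$, the permutation distribution function of $\sum_lT_l^2$ converges to that of $\chi_q^2$, uniformly in its argument and over $\{e:\psi(e)\le\psi_n\}$.

By Theorem 3.3(i), we can choose such constants with $\mathbb P(\hat\psi\le\psi_n)\to1$. Finally, $qF_{q,d}$ converges in law to $\chi_q^2$. ∎

## S.4 Necessity of the design conditions

**Proof of Theorem 6.1.** Write $d=d_n$.

*Step 1: the regressor and the errors.* Let $\ell=\min(\lfloor k_n/2\rfloor,d)$ and $n_0=\lfloor n/(3\ell)\rfloor$. Then $n_0\to\infty$, and $d\le C'\ell\log n$ for a constant $C'$.

Let $a$ have $n_0$ entries equal to $2/\sqrt{6n_0}$, another $2n_0$ entries equal to $-1/\sqrt{6n_0}$, and zeros elsewhere. Then $a^\top\mathbf 1=0$ and $\|a\|=1$. For large $n$,
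$$\sum_ja_j^3=(6n_0)^{-1/2},\qquad n\sum_ja_j^4=\frac n{2n_0}\le2\ell\le k_n.$$

Put $K=L\ell$, where $L$ is a fixed integer chosen below. Let $J_1,\dots,J_K$ be i.i.d. uniform indices, let $w_j=\#\{i:J_i=j\}$, and let $\xi\sim N(0,I_n)$ be independent of them. The vector
$$\varepsilon^*=\big(\xi+\sqrt{n/K}\,w\big)/\sqrt2$$
is exchangeable. Let $Q_n$ be the law of $a^\top\varepsilon^*$. It has mean zero, variance one and a density bounded by $1$.

*Step 2: the upper tail of $Q_n$.* The variables $U_i=\sqrt{n/K}\,a_{J_i}$ are i.i.d. with mean zero and variance $1/K$. They satisfy
$$\mu_3:=\sum_i\mathbb EU_i^3\ge(2L)^{-1/2},\qquad\sum_i\mathbb EU_i^4\le2/L,\qquad\sum_i\mathbb E|U_i|^3\le\sqrt{2/L}.$$
We have $Q_n(z,\infty)=\mathbb Ef(\sum_iU_i)$, where $f(x)=1-\Phi(\sqrt2z-x)$ has bounded derivatives of all orders.

Replace the $U_i$ one at a time by independent $N(0,1/K)$ variables, and let $Z\sim N(0,1)$. Taylor's theorem gives
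$$Q_n(z,\infty)=\mathbb Ef(Z)+\frac16\sum_i\mathbb EU_i^3\;\mathbb Ef'''(S_i)+O(1/L),$$
where $S_i$ is the partly replaced sum with its $i$th term omitted. The same replacement argument, applied to $f'''$, gives $\mathbb Ef'''(S_i)=\mathbb Ef'''(Z)+O(L^{-1/2})$. Since $\mathbb Ef(Z+x)=1-\Phi(z-x/\sqrt2)$, we obtain
$$Q_n(z,\infty)=\alpha+\frac{\mu_3(z^2-1)\Phi'(z)}{12\sqrt2}+O(1/L),$$
uniformly in $n$.

As $\alpha\le0.15$, we have $z>1$. We may therefore fix $L$ so large that $C'/L\le1/2-c_0$ and, for some $c>0$ and all large $n$,
$$Q_n(z,\infty)\ge\alpha+c. \tag{S.6}$$
Put $\lambda=\exp(d/K)$. Then $\lambda\le n^{1/2-c_0}$ and $K\le Ln^{c_0}$, so
$$\lambda K^2/n\to0. \tag{S.7}$$

*Step 3: the covariates.* Let $\hat g_1,\dots,\hat g_n$ be i.i.d. $N(0,I_d)$, independent of the above. Set $g_j=\hat g_j$ if $d/2\le\|\hat g_j\|^2\le2d$, and $g_j=\sqrt d\,\hat g_j/\|\hat g_j\|$ otherwise. Then $g_j$ has mean zero and covariance $c_dI$. Both $|c_d-1|$ and $\mathbb P(g_j\ne\hat g_j)$ are exponentially small in $d$.

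Let $G$ have rows $g_j^\top$, and put
$$P=I-\mathbf 1\mathbf 1^\top/n-aa^\top,\qquad\Sigma=G^\top PG/n.$$
Take the column space of $X$ to be the orthogonal complement of that of $PG$. It contains $\mathbf 1$ and $a$. We use $a$ as the regressor of interest and choose the other columns orthogonal to it.

We have
$$\mathbb E\|G^\top G/n-c_dI\|_F^2\le4d^2/n,\qquad\mathbb E\operatorname{tr}\{G^\top(I-P)G\}/n=2c_dd/n.$$
Hence $\|\Sigma-I\|_F\to0$ in probability.

The $j$th row of $PG$ is the transpose of $\tilde g_j=g_j-G^\top\mathbf 1/n-a_jG^\top a$. Since $\max_j|a_j|\to0$, we have $\max_j\|\tilde g_j-g_j\|=o_p(\sqrt d)$. Moreover, $M_{jj}=\tilde g_j^\top\Sigma^{-1}\tilde g_j/n$. Thus, with probability tending to one, the design has $d$ residual degrees of freedom and $\kappa\le3$.

*Step 4: the large errors cannot be seen in the residuals.* Define
$$\mathcal S(y)=\big(a^\top y,\ G^\top Py/\sqrt n\big),$$
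and let $\gamma_d$ denote the law $N(0,I_d)$. Given $G$, the law of $\mathcal S(\beta a+\xi)$ is $N(\beta,1)\otimes N(0,\Sigma)$. By Step 3, this is within $o_p(1)$ of $N(\beta,1)\otimes\gamma_d$ in total variation. We claim that
$$\big\|\operatorname{Law}(\mathcal S(\varepsilon^*)\mid G)-Q_n\otimes\gamma_d\big\|_{TV}\to0\quad\text{in probability}. \tag{S.8}$$

The second component of $\mathcal S(\varepsilon^*)$ can be written as
$$\big(\Sigma^{1/2}\xi'+K^{-1/2}G^\top Pw\big)/\sqrt2,$$
where $\xi'\sim\gamma_d$ is independent of $a^\top\xi$, $G$ and $J=(J_1,\dots,J_K)$. We make three replacements, each of which costs $o_p(1)$ in total variation.

1. Replace $\Sigma$ by $I$, using Step 3.
2. Replace $G^\top Pw$ by $G^\top w$. Shifting $\gamma_d$ costs at most the length of the shift, and $\mathbb E\|G^\top(I-P)w\|^2/K=c_dd(K+1)/n\to0$.
3. Replace each $g_{J_i}$ by $\hat g_{J_i}$. This is allowed because $K\le Ld$ implies $K\,\mathbb P(g_1\ne\hat g_1)\to0$.

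The second component is now $(\xi'+m_J)/\sqrt2$, where $m_J=K^{-1/2}\sum_i\hat g_{J_i}$.

Condition on $\mathcal A=(a_{J_1},\dots,a_{J_K})$. The $J_i$ are then independent, and each is uniform on one of the at most three level sets of $a$. Let $D$ be the event that they are distinct, so that $\mathbb P(D^c)\le K^2/n\to0$. Define
$$\Lambda(y)=\mathbb E\Big[\mathbb 1_D\,\frac{dN(m_J/\sqrt2,\,I/2)}{d\gamma_d}(y)\ \Big|\ \mathcal A,\hat g\Big].$$
Then $\int\Lambda\,d\gamma_d=\mathbb P(D\mid\mathcal A)\to1$ in probability.

Let $J'$ be a conditionally independent copy of $J$ given $\mathcal A$, with corresponding event $D'$. Let $\rho K$ be the number of indices that $J$ and $J'$ share. For fixed $J,J'$ in $D\cap D'$, the vectors $m_J$ and $m_{J'}$ are standard Gaussian with coordinatewise correlation $\rho$.

Averaged over $\hat g$, the product of the densities of $N(m_J/\sqrt2,I/2)$ and $N(m_{J'}/\sqrt2,I/2)$ factors over coordinates. Each factor is the standard bivariate normal density with correlation $\rho/2$, evaluated at $(y_i,y_i)$. Dividing it by $\Phi'(y_i)$ and integrating gives $(1-\rho/2)^{-1}$, which is at most $\exp(\rho)$. Hence
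$$\mathbb E\Big[\int\Lambda^2d\gamma_d\ \Big|\ \mathcal A\Big]\le\mathbb E\big[\mathbb 1_{D\cap D'}\,\lambda^{\rho K}\mid\mathcal A\big].$$

For a level set $\mathcal C$, let $K_{\mathcal C}=\#\{i:J_i\in\mathcal C\}$, which is determined by $\mathcal A$. Given $J$, the indices $J_i'$ are independent, and one drawn from $\mathcal C$ belongs to $J$ with probability at most $K_{\mathcal C}/|\mathcal C|$. The last display is therefore at most
$$\exp\Big(\lambda\sum_{\mathcal C}K_{\mathcal C}^2/|\mathcal C|\Big).$$
The exponent has expectation at most $\lambda(3K+K^2)/n$, which tends to zero by (S.7).

It follows that $\int(\Lambda-1)^2d\gamma_d\to0$ in probability. Thus the law of the second component, given $(\mathcal A,\hat g)$, tends to $\gamma_d$ in total variation, in probability and hence in mean. The first component is a function of $\mathcal A$ and the independent variable $a^\top\xi$. This proves (S.8).

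We now fix a deterministic sequence of matrices $G$ along which the conclusions of Steps 3 and 4 hold.

*Step 5: comparison of tests.* Let $\phi_n$ be valid tests, and let $\mathcal N=\{X\theta:\beta=0\}$. The statistic $\mathcal S(y)$ determines the projection $y^\perp$ of $y$ on $\mathcal N^\perp$. Let $\chi$ be an independent standard Gaussian vector in $\mathcal N$, and define
$$\bar\phi_n(\mathcal S(y))=\mathbb E\,\phi_n(y^\perp+\tau_n\chi).$$
Shifting $\tau_n\chi$ by the projection of $\varepsilon$ on $\mathcal N$ costs at most $\|\varepsilon\|/\tau_n$ in total variation. So we can take $\tau_n$ large enough that, for all $\beta$ and for $\varepsilon\in\{\xi,\varepsilon^*\}$,
$$\big|\mathbb E\phi_n(\beta a+\tau_n\chi+\varepsilon)-\mathbb E\bar\phi_n(\mathcal S(\beta a+\varepsilon))\big|\le1/n.$$

Put $f_n(x)=\int\bar\phi_n(x,y)\,\gamma_d(dy)$. By validity and Step 4,
$$\int f_n\,dN(0,1)\le\alpha+o(1),\qquad\int f_n\,dQ_n\le\alpha+o(1), \tag{S.9}$$
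and
$$\int f_n\,dN(h,1)\ge\inf_{\theta:\,\beta=h}\mathbb E_\theta\phi_n-o(1).$$

Suppose that the conclusion of the theorem fails. Then, along a subsequence, the last bound and the first bound in (S.9) give
$$\int\big(\mathbb 1\{x>z\}-f_n(x)\big)\big(\exp(hx)-\exp(hz)\big)\Phi'(x)\,dx\le o(1).$$
The integrand is nonnegative, so $f_n\to\mathbb 1_{(z,\infty)}$ in Lebesgue measure on bounded sets. The laws $Q_n$ are tight and have uniformly bounded densities. Hence $\int f_n\,dQ_n-Q_n(z,\infty)\to0$ along the subsequence. By (S.6), this contradicts the second bound in (S.9). ∎
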